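\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\G}{\mathcal G}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathfrak X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\n}{\mathfrak n}
\newcommand{\el}{\mathfrak l}
\newcommand{\Nm}{\mathbf N}
\DeclareMathOperator{\Gal}{Gal}
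\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sp}{Sp}

\title[A Main Conjecture for Fields with a Real Place]{An Iwasawa Main Conjecture for Number Fields with a Real Place}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field with at least one real place, $p$ an odd prime and $H=F(\mu_p)$. Assume that no prime above $p$ splits in $H/H^+$, which is automatic if $p$ is unramified in $F$. We prove that the leading terms of the zeta function of $H^+$ at the negative odd integers, normalized by the regulators of Borel and Soul\'e, are interpolated by pseudo-measures, and that these determine the Fitting ideal of the minus part $X^-$ of the unramified Iwasawa module of $H$. For totally real $F$ this is due to Deligne--Ribet and Wiles. Here $F$ may have any number of complex places and any Galois group. We also construct $p$-adic zeta functions for $F$ itself, and prove the main conjecture for them up to the quotient of an Iwasawa function by its Tate twist. The proof rests on congruences for equivariant degrees on compact arithmetic quotients of symplectic groups of every rank.
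\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a number field $F$ with $r_1\ge1$ real places and $r$ complex places. Put $H=F(\mu_p)$, $H_\infty=F(\mu_{p^\infty})$ and $\G=\Gal(H_\infty/F)$. Let $\kappa:\G\to\Z_p^\times$ be the cyclotomic character and $\gamma$ a topological generator of $\G$. A real place provides an element $c\in\G$ with $\kappa(c)=-1$. We write $H^+$ for its fixed field in $H$ and $*^\pm$ for its eigenspaces, and we set
$$\Lambda:=\Z_p[[\G]]^+,\qquad e:=[H^+:F].$$
Let $X$ be the Galois group of the maximal unramified abelian pro-$p$ extension of $H_\infty$. Let $\X$ be the \emph{plus part} of the Galois group of the maximal abelian pro-$p$ extension of $H_\infty$ unramified outside $p$. For totally real $F$ one has the following \cite{DR,Wi}.

\begin{theorem}[Deligne--Ribet, Wiles]\label{wiles}
If $r=0$, there is a unique $\zeta\in(\gamma-1)^{-1}\Lambda$ with $\kappa^n(\zeta)=\zeta_F(1-n)\prod_{\p\mid p}(1-\Nm\p^{n-1})$ for all even $n\ge2$, and
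$$\Fitt_\Lambda(\X)=((\gamma-1)\zeta).$$
\end{theorem}

This theorem has been refined by Greither--Popescu \cite{GP} and many others. Building on the work of Dasgupta--Kakde \cite{DK}, Gambheera \cite{Ga} computed the Fitting ideal of a $T$-modified version of $X^-$ and conjectured a formula for that of $X^-$. All these results need a totally real base field. As soon as $r>0$, every value $\zeta_F(1-n)$ is zero, $\X$ has rank $r$, and Hilbert modular varieties are no longer available.

The conjectures of Kato \cite{Ka} and Perrin-Riou \cite{PR} predict what should replace Theorem \ref{wiles}; see \cite{BKS} for the expected congruences. The cases known to us rest on cyclotomic or elliptic units \cite{HK,Ru}. For instance, Zhang's recent main conjecture over complex cubic fields \cite{Zh} is proved by reduction to these two. Kings--Sprang \cite{KSp} construct $p$-adic $L$-functions over totally imaginary fields from critical values of Hecke characters. Our goal is to treat a general field of mixed signature, for which there are neither explicit units nor critical values.

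\begin{assumption}\label{assumption}
$r_1\ge1$, $r\ge1$, and no prime above $p$ splits in $H/H^+$.
\end{assumption}

The last condition says that $[F_\p(\mu_p):F_\p]$ is even for all $\p\mid p$. It holds if $p$ is unramified in $F$. Note that the assumption passes from $F$ to $H^+$.

We now define the numbers to be interpolated. Fix embeddings $\iota_1,\dots,\iota_r:\overline F\to\C$ inducing the complex places. For even $n\ge2$, the space $K_{2n-1}(F)\otimes\Q$ has a basis $y_1,\dots,y_r$. Let $b_n$ be the real cohomology class of the discrete group $GL(\C)$ defined by the invariant form
\begin{equation}\label{borel}
\frac{(n-1)!^2}{(2n-1)!\,(2\pi i)^{n-1}}\,\tr\big((h^{-1}dh)^{2n-1}\big)
\end{equation}
on positive hermitian matrices $h$. The Borel regulator $R_{\infty,n}:=\det(b_n(\iota_jy_i))$ is nonzero, and the leading term $\zeta_F^*(1-n)$ is a rational multiple of it \cite{Bo}. By Soul\'e \cite{So}, the \'etale Chern class is an isomorphism
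\begin{equation}\label{soule}
c_n:K_{2n-1}(F)\otimes\Q_p\xrightarrow{\ \sim\ }H^1(\OO_F[1/p],\Q_p(n))=\Hom_\G(\X,\Q_p(n)).
\end{equation}
For $\sigma=(\sigma_1,\dots,\sigma_r)\in\X^r$ put $R_{p,n}(\sigma):=\det(c_n(y_i)(\sigma_j))$, where in the $j$-th column $\Z_p(1)$ is trivialized by $(\iota_j^{-1}\exp(2\pi i/p^k))_k$. Then
$$z_n(\sigma):=\prod_{\p\mid p}(1-\Nm\p^{n-1})\cdot\frac{\zeta_F^*(1-n)}{R_{\infty,n}}\cdot R_{p,n}(\sigma)\ \in\Q_p$$
is independent of the basis. The following is our main result.

\begin{theorem}\label{main}
Suppose that Assumption \ref{assumption} holds and that $F=H^+$. For every $\sigma\in\X^r$ there is a unique $\zeta_\sigma\in(\gamma-1)^{-1}\Lambda$ with $\kappa^n(\zeta_\sigma)=z_n(\sigma)$ for all even $n\ge2$, and
$$\Fitt_\Lambda\big(\X/\langle\sigma_1,\dots,\sigma_r\rangle\big)=((\gamma-1)\zeta_\sigma).$$
\end{theorem}

Let $\Theta_\sigma$ be the image of $\zeta_\sigma$ under the isomorphism $\Lambda\to\Z_p[[\G]]^-$, $\gamma\mapsto\kappa(\gamma)\gamma^{-1}$.

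\begin{corollary}\label{minus}
Under the same hypotheses,
$$\Fitt_{\Z_p[[\G]]^-}(X^-)=(1-\kappa(\gamma)\gamma^{-1})\cdot\big(\Theta_\sigma\ ;\ \sigma\in\X^r\big).$$
\end{corollary}

Thus, for every field $F$ of mixed signature and every odd prime $p$ not dividing its discriminant, zeta values and regulators determine the Fitting ideal of $X^-$ over $\Z_p[[\Gal(H_\infty/H)]]$. Neither $\mu=0$ nor Leopoldt's conjecture is used. If we keep $F$ as the base field instead of passing to $H^+$, we obtain the following.

\begin{theorem}\label{general}
Suppose that Assumption \ref{assumption} holds. There is $\xi\in\Lambda$, with $\kappa^n(\xi)\ne0$ for all even $n\ge0$, such that the following holds, where $\xi'$ is the image of $\xi$ under $\gamma\mapsto\kappa(\gamma)^{-2}\gamma$. For every $\sigma\in\X^r$ there is a unique $\zeta_\sigma\in(\xi'(\gamma-1))^{-1}\Lambda$ with $\kappa^n(\zeta_\sigma)=z_n(\sigma)$ for all even $n\ge2$, and
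$$\xi\cdot\Fitt_\Lambda\big(\X/\langle\sigma_1,\dots,\sigma_r\rangle\big)=\xi'\cdot((\gamma-1)\zeta_\sigma).$$
\end{theorem}

We expect $\xi$ to be a unit, but we prove this only for $F=H^+$. Remark \ref{last} reduces the general case to $e-1$ numerical conditions. We do not treat totally imaginary fields, trivial zeros, or equivariant refinements such as those of \cite{Ga}.

Let us outline the proof. As in Borel's work, $z_2(\sigma)z_4(\sigma)\cdots z_{2g}(\sigma)$ is essentially the integral $Z_g$ of a cohomology class over an arithmetic orbifold. We use a form of $\Sp_{2g}$ that is compact at the real places, so that the orbifold is compact. Using Sullivan's Galois symmetry \cite{Su}, we interpret $Z_g$ as the degree of an equivariant map. It therefore becomes integral when the degrees on the fixed loci are added. These loci split as products, and one deduces that $Z(t)=\sum Z_gt^g$ satisfies
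\begin{equation}\label{key}
Z(Qt)/Z(t)\in\Z_p[[t]],\qquad Q:=\kappa(\gamma)^2.
\end{equation}
If $e=1$ and $(Q-1)Z_1$ is a unit, \eqref{key} contains all the Kummer congruences. To reach this situation we modify the orbifolds at auxiliary primes. This preserves \eqref{key} and divides the zeta values by the algebraic side of the main conjecture.

Several ingredients are borrowed. Brown \cite{Br} used finite subgroups of arithmetic groups to obtain congruences for zeta values of totally real fields; see also \cite{Pa}. Quotients as in \eqref{key} come from the theory of quiver moduli \cite{Re,KSo}. Our modifications satisfy the relations of a Kolyvagin system \cite{MR}, and they use degree one classes at auxiliary primes as in \cite{CV}.

Section 2 contains two algebraic lemmas and a congruence for degrees. In Section 3 we construct the modified quotients and compute their masses. In Section 4 we prove \eqref{key} for them. In Section 5 we choose the auxiliary primes and deduce the theorems. Assumption \ref{assumption} is in force throughout.

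\section{Algebraic and topological preliminaries}

\begin{definition}
Let $A$ be a commutative ring. A \emph{presentation of deficiency $r$} of an $A$-module $N$ is an isomorphism $N\cong A^{k+r}/(\rho_1,\dots,\rho_k)$. Given one, and $\sigma\in N^r$ with lifts $\tilde\sigma_j$, put
$$\det\nolimits_N(\sigma):=\det(\rho_1,\dots,\rho_k,\tilde\sigma_1,\dots,\tilde\sigma_r).$$
This element generates $\Fitt_A(N/\langle\sigma_1,\dots,\sigma_r\rangle)$.
\end{definition}

\begin{lemma}\label{cramer}
For $\sigma,\sigma'\in N^r$ we have $\det_N(\sigma)\,\sigma_1'\wedge\dots\wedge\sigma_r'=\det_N(\sigma')\,\sigma_1\wedge\dots\wedge\sigma_r$ in $\bigwedge^rN$.
\end{lemma}

\begin{proof}
For vectors $x_1,\dots,x_{k+r}$ and $y\in\bigwedge^rA^{k+r}$ one has
$$\det(x)\,y=\sum_{|I|=r}\pm\det(x_{I^c}\wedge y)\,x_I.$$
Indeed, this holds when the $x_i$ form a basis, hence identically. Take $x=(\rho,\tilde\sigma)$ and $y=\bigwedge_j\tilde\sigma_j'$. Only one term survives in $\bigwedge^rN$.
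\end{proof}

For $\lambda\in\Lambda$ write $\lambda[i]:=\kappa^{2i}(\lambda)$, so that $\gamma[i]=Q^i$. The ring $\Lambda$ is a product of local rings $\Lambda^{(j)}$, $j\in\Z/e$, with maximal ideals $(p,\gamma-Q^j)$. The value $\lambda[i]$ depends only on the component of $\lambda$ in $\Lambda^{(i)}$.

\begin{lemma}\label{series}
Let $Z(t)=\sum Z_gt^g\in1+t\Q_p[[t]]$. Suppose that $Z(Qt)/Z(t)\in\Z_p[[t]]$ and $(Q^e-1)Z_e\in\Z_p^\times$. Then there are $f\in\Lambda^\times$ and $\xi\in\Lambda$, with $\xi$ equal to $1$ in $\Lambda^{(0)}$, such that
$$Z_g=\xi[g]\prod_{i=1}^g\frac{f[i]}{Q^i-1}\qquad\text{for all }g\ge0.$$
\end{lemma}

\begin{proof}
Let $\Lambda$ act on $\Q_p[[t]]$ by $\lambda\cdot t^g=\lambda[g]t^g$. The group $\mathcal M=\Z_p[[t]]Z$ is compact for coefficientwise convergence and stable under $\gamma$, so it is a $\Lambda$-module. In particular it contains the $\Lambda^{(0)}$-component $W=\sum_kZ_{ek}t^{ek}$ of $Z$. As $W(0)=1$, we get $\mathcal M=\Z_p[[t]]W$. Therefore
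$$Y:=W(Qt)/W(t)=1+(Q^e-1)Z_et^e+\cdots\ \in\Z_p[[t^e]].$$

For $j\ge0$ put $\mathcal M_j=t^j\Z_p[[t^e]]W$. This is a $\Lambda^{(j)}$-module, and $\gamma-Q^j$ acts on $\mathcal M_j/p\cong\Fp[[t^e]]$ as multiplication by the uniformizer $Q^j(Y-1)$. By Nakayama's lemma, $t^jW$ generates $\mathcal M_j$. Hence $(\gamma-1)W=f_0\cdot(t^eW)$ for some $f_0\in\Lambda^{(0)}$, that is,
$$(Q^{ek}-1)Z_{ek}=f_0[ek]\,Z_{ek-e}.$$
Taking $k=1$ shows that $f_0$ is a unit. For $0<j<e$, the $\Lambda^{(j)}$-component of $Z$ lies in $\mathcal M_j$. So $Z_{j+ek}=\xi_j[j+ek]Z_{ek}$ for some $\xi_j\in\Lambda^{(j)}$. Now take $\xi=(1,\xi_1,\dots,\xi_{e-1})$ and $f=(f_0,\gamma-1,\dots,\gamma-1)$.
\end{proof}

We turn to topology. Fix $m\ge1$ and a finite set of primes $\q$ of $F$ with $\Nm\q\equiv1\pmod{p^m}$.

\begin{definition}
A \emph{lamination} is a Hausdorff space with charts $\R^k\times O$, with $O$ open in some $\prod_\q F_\q^{k_\q}$, whose transition maps are locally products of a real analytic map and $F_\q$-analytic maps. We write $T$ for the tangent bundle of the leaves and $o$ for its orientation sheaf.
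\end{definition}

The Haar measure of a compact open subset of $\prod F_\q^{k_\q}$ is a $p$-adic integer. Its class modulo $p^m$ is invariant under transition maps, because the absolute value of a Jacobian is a product of powers of the $\Nm\q$. This is Serre's invariant \cite{Se1}. Compactly supported sheaf cohomology is right exact in top degree, so these measures glue. For a compact lamination $M$ we obtain
$$\int_M:H^{\rm top}(M,o\otimes\Z/p^m)\longrightarrow\Z/p^m.$$
Pulling back to a covering of degree $d$ multiplies the integral by $d$.

Let a finite $p$-group $P$ act on $M$. The action is locally linearizable, so the fixed loci are laminations. A \emph{triangulation} of $M$ is a decomposition into finitely many $P$-stable families of simplices $S\times\Delta^i$, where $S$ is a profinite $P$-set and $P$ acts trivially on $\Delta^i$. We require that it triangulate each leaf, and that the set $M_0$ of vertices be of the form $\{0\}\times O$ in a chart around each vertex.

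\begin{proposition}\label{degree}
Let $M$ be compact and triangulated. Let $\mathcal F\to M$ be a locally trivial $P$-equivariant bundle of pointed CW complexes containing the fibrewise one-point compactification $S^T$ of $T$. Suppose that for all $x\in M$ and $P'\subseteq P_x$, the number $k=\dim T_x^{P'}$ is at least $2$, the space $\mathcal F_x^{P'}$ is $(k-1)$-connected, and $\pi_k(\mathcal F_x^{P'})\cong\Z/p^m$ is generated by the sphere $S^{T_x^{P'}}$.

For an equivariant section $s$ and $\delta\in P$, let $[s^\delta]\in H^{\rm top}(M^\delta,o\otimes\Z/p^m)$ be the pullback of the fibrewise reduced fundamental class of $\mathcal F^\delta$. Then
$$\delta\longmapsto\int_{M^\delta}[s^\delta]$$
is the reduction modulo $p^m$ of a virtual permutation character of $P$.
\end{proposition}

\begin{proof}
The space $M\setminus M_0$ retracts equivariantly onto the part of the barycentric subdivision spanned by the barycentres of the simplices of positive dimension. A simplex of this part with stabilizer $P'$ has dimension less than $\dim T^{P'}$. So there is no obstruction to deforming $s$ to the base section over it. Such a deformation spreads from one simplex to a clopen set of simplices in its family, because equivariant CW complexes are neighbourhood extensors. We may therefore assume that $s$ is the base section outside small discs centred at the points of $M_0$.

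At $x\in M_0$ we get a pointed $P_x$-map $S^{T_x}\to\mathcal F_x$. Each pair $(\mathcal F_x^{P'},S^{T_x^{P'}})$ is $\dim T_x^{P'}$-connected, so this map deforms to a self-map of $S^{T_x}$. The degrees of such a self-map on the fixed spheres are the numbers of fixed points of a virtual $P_x$-set \cite[\S8.5]{tD}. Let $\chi_x$ be its character.

Local degrees are locally constant. So we can partition $M_0$ into clopen sets $P\times_{P_x}O$, with $O$ a stable compact open subset of a linear representation of $P_x$, such that the local degree of $s^\delta$ is $\chi_x(\delta)$ on all of $O^\delta$. This piece contributes the function induced from $\delta\mapsto\chi_x(\delta)\operatorname{vol}(O^\delta)$. Write $O$ as a union of cosets of a stable lattice $L$. Since $|P|$ is invertible on $L$, every coset fixed by $\delta$ meets $O^\delta$ in one coset of $L^\delta$. Hence $\operatorname{vol}(O^\delta)\equiv|(O/L)^\delta|$, which is a permutation character.
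\end{proof}

We also need three theorems on the $p$-completion $\widehat{\,\cdot\,}$ of Bousfield and Kan. Here $U=\Sp(g)$ is the compact symplectic group and $P$ is a finite $p$-group.

\begin{itemize}
\item[(T1)] For a finite $P$-complex $S$, the natural map $\widehat{S^P}\to(\widehat S)^{hP}$ is a weak equivalence \cite{Ca,La}.
\item[(T2)] If $P\subseteq U$ has centralizer $U'$, the natural map from $\widehat{BU'}$ to the component of the inclusion in $\Map(BP,\widehat{BU})$ is a weak equivalence \cite{DZ,JMO}.
\item[(T3)] A self-equivalence of $\widehat{BU}$ acting trivially on $H^*(BU,\Z_p)$ is homotopic to the identity \cite{JMO}, \cite[Theorem 1.1]{AGMV}.
\end{itemize}

\section{The modified arithmetic quotients}

Let $B$ be the quaternion algebra over $F$ ramified at the real places and, if $r_1$ is odd, at one prime above $p$. By Assumption \ref{assumption}, $H$ splits $B$. Let $G_g$ be the unitary group of $V_g=B^g$ with the form $\sum\bar x_iy_i$. It is an anisotropic inner form of $\Sp_{2g}$. Every hermitian $B$-space of rank $g$ that is positive at all real places is isometric to $V_g$. At a place $v$ where $B$ splits, $V_g\otimes F_v=E_v\oplus E_v$ with $E_v$ symplectic of dimension $2g$, and $G_g(F_v)=\Sp(E_v)$.

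Fix a maximal order $\OO_B$ and a prime $\el\nmid2p$, unramified over $\Q$, whose Frobenius generates $\G$. We take this Frobenius for $\gamma$, so that $Q=\Nm\el^2$.

Fix $g_0\ge e$ and $\nu\ge1$, let $1\le g\le g_0$, and let $m$ be large. An \emph{auxiliary prime} is a prime $\q\nmid p\el$ with $\Nm\q\equiv1\pmod{p^{2m}}$. We let $\n$ denote a product of at most $\nu$ distinct auxiliary primes. A quantity is \emph{bounded} if it is bounded independently of $m$, $\n$ and the Galois elements below. We write
$$x\approx y\quad\text{if}\quad x-y\in p^{m-C}\Z_p\ \text{ with $C$ bounded.}$$

In a decomposition group of each auxiliary prime, choose a Frobenius element $\phi_\q$ and a lift $\tau_\q$ of a generator of tame inertia. Each defines a Kummer character $F_\q^\times\to\mu_{p^m}$, and we identify $\mu_{p^m}$ with $\Z/p^m$ by $\iota_1$. We normalize $\tau_\q$ so that its character is the valuation. The character of $\phi_\q$ is denoted by $\chi_\q$. It is trivial on $\mu_{p^m}$.

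\begin{definition}
Define
$$\Y_g:=D_g\times\Sigma_g\times\mathcal L_g\times\prod_{\q\mid\n}\Omega_{g,\q},$$
where the factors are the following.
\begin{itemize}
\item $D_g=\prod_{j=1}^r\Sp_{2g}(\C)/\Sp(g)$ is the symmetric space of $G_g$.
\item $\Sigma_g$ is the discrete set of cells of the Bruhat--Tits building of $G_g(F\otimes\Q_p)$. A cell of dimension $i$ carries the sign $(-1)^i$.
\item $\mathcal L_g$ is the discrete set of self-dual $\OO_B[1/p\n]$-lattices in $V_g$.
\item $\Omega_{g,\q}=\Sp(E_\q)\times_{(F_\q^\times)^g\rtimes S_g}\R^g$ is the space of pairs consisting of a frame and a point of its apartment. A \emph{frame} is an unordered family of $g$ ordered pairs of lines $(L_i,L_i')$ in $E_\q$, spanning mutually orthogonal hyperbolic planes.
\end{itemize}
\end{definition}

The group $G_g(F)$ acts properly discontinuously and cocompactly on the lamination $\Y_g$. If we add to each lattice a symplectic basis modulo $\el$, the action becomes free. The quotient is then a compact lamination $M_g$ with an action of $\overline G_g=\Sp_{2g}(\OO_F/\el)$.

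Replacing each $\Omega_{g,\q}$ by the building at $\q$ gives a compact stratified space $\overline M_g$. Its quotient by $\overline G_g$, stratified by facets and orbit types, can be triangulated \cite{Go}. Over each facet, $\Omega_{g,\q}$ is a product with a profinite set. So the triangulation pulls back to an equivariant triangulation of $M_g$.

Now let $\sigma=(\sigma_1,\dots,\sigma_r)$ with $\sigma_j\in\Gal(\overline F/H_\infty)$. Let $\delta\in G_g(F)$ have $p$-power order and centralizer $J$. We define classes on the fixed locus $\Y_g^\delta$.

Over $H_\infty$ the group $J$ is a product of a symplectic group and general linear groups. Let $U_J$ be a maximal compact subgroup of $J(\C)$, formed with $\iota_j$. Then $H^*(BU_J,\Z)$ is a polynomial ring on classes $y$ of even degree, and the product of their suspensions generates $H^{\rm top}(U_J,\Z)$. This product orients the Lie algebra $\mathfrak u_J$. It therefore orients the $j$-th factor of $D_g^\delta$, whose tangent space is $i\mathfrak u_J$.

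Let $\Z$ act through $\sigma_j$ on the simplicial scheme $BJ_{\overline F}$. Its \'etale cohomology $H^*(BU_J,\Z_p)$ is even and fixed by $\sigma_j$, so each $y$ lifts uniquely to equivariant cohomology. Pull the lift back to $BJ(F)\times S^1$ and take the slant product with $[S^1]$. This gives $y(\sigma_j)\in H^{\deg y-1}(J(F),\Z_p)$. Put
$$\omega_J(\sigma_j):=\prod_yy(\sigma_j).$$
Twisted by the orientation, this class is independent of the generators, and it is multiplicative for products of groups.

Next, pass to the covering on which the lines of each frame are ordered. Pushing out $L_i\setminus0$ along $\chi_\q$ gives a $\Z/p^m$-torsor, with class $a_{\q,i}\in H^1$. On $\Omega_{g,\q}^\delta$ the element $\delta$ permutes the lines $L_i$, and the leaves have one coordinate for each orbit. Let $a_\q^\delta$ be the product of the $a_{\q,i}$ over representatives of the orbits, and orient the leaves in the same order.

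\begin{definition}
The \emph{mass} of $\delta$ is
$$I(\delta):=\int_{J(F)\backslash\Y_g^\delta}\ \prod_{j=1}^r\omega_J(\sigma_j)\prod_{\q\mid\n}a_\q^\delta.$$
Components are counted with the signs of $\Sigma_g$. The integral is computed on the covering given by a basis modulo $\el$ and an ordering of the lines, and is divided by the degree of that covering. So $I(\delta)$ has bounded denominator and is defined up to $\approx$. We write $Z_g(\n,\sigma):=I(1)$ and $Z_0(\n,\sigma):=1$.
\end{definition}

\begin{remark}\label{EP}
The integrand does not involve $\Sigma_g$. Hence an orbit of cells under $J(F\otimes\Q_p)$ with stabilizer $J_0$ contributes a constant times $\pm\operatorname{vol}(J_0)^{-1}$. The signed sum of these inverse volumes is Serre's Euler--Poincar\'e measure. It is the same for all contractible complexes with compact open stabilizers and finitely many orbits of cells \cite[\S3]{Se2}, \cite[\S2]{Ko}. The fixed set of $\delta$ in the building is such a complex, so we may replace it by any other. The loss of precision is bounded, because $G_g(F\otimes\Q_p)$ has finitely many conjugacy classes of elements of finite order.
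\end{remark}

For $J=G_g$ the generators are $c_2,c_4,\dots,c_{2g}$. They are the components of $c(V_g)^{1/2}$, where $c(V_g)$ is Grothendieck's total \'etale Chern class \cite{Gr} of the $F$-linear representation $V_g$. In the rest of this section, $n$ runs over $2,4,\dots,2g$.

\begin{proposition}\label{mass}
There is a constant $\eta=\pm2^{-r_1}$, independent of $g$, such that
$$Z_g(1,\sigma)\approx\prod_n\eta\,z_n(\sigma).$$
\end{proposition}

\begin{proof}
For $\n=1$, $M_g$ is a closed manifold and the integrand has coefficients in $\Z_p$, so we may compute rationally. The Chern classes of a flat bundle are torsion. Hence $c_n(\sigma_j)$ is half the corresponding class of $V_g$, and by the Whitney formula the latter comes from a primitive class of $GL(F)$. On $K_{2n-1}(F)$ this primitive class is, by definition, the map \eqref{soule} evaluated at $\sigma_j$.

Similarly, the class $b_{n,j}$ of the form \eqref{borel} on the $j$-th factor of $D_g$ is half the pullback of the primitive class $\iota_j^*b_n$. Primitive classes are dual to $K_{2n-1}(F)\otimes\Q$. Expanding both families in the basis dual to $y_1,\dots,y_r$, we get
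$$Z_g(1,\sigma)\approx\prod_nR_{p,n}(\sigma)\cdot\frac{\int\prod_j\prod_nb_{n,j}}{\prod_nR_{\infty,n}},$$
where the fraction is rational.

It remains to compute a volume. All signs denoted by $\pm$ below are independent of $g$ and of the even number $n$. The suspension of $c_n$ is represented by $\pm\theta_n$, where
$$\theta_n=\frac{(n-1)!^2}{(2n-1)!\,(2\pi i)^n}\tr\big((x^{-1}dx)^{2n-1}\big).$$
As $n$ is even, \eqref{borel} takes the value $2\pi\,\theta_n(X_1,\dots,X_{2n-1})$ on $iX_1,\dots,iX_{2n-1}$.

Use the local measures defined by the Chevalley volume form of $\Sp_{2g}$. Then $\Sp(g)$ has volume $\varpi=\prod_n(2\pi)^n/(n-1)!$; see \cite[\S7]{Gs}. At a complex place, the factor $2^{\dim G_g}$ in the Tamagawa measure equals the Jacobian of $x\mapsto h=xx^*$. So the measure of $G_g(F\otimes\R)$ pushes forward to
$$\varpi^{[F:\Q]}\prod_j\prod_n(\pm b_{n,j}/2\pi)$$
on $D_g$.

The Tamagawa number of $G_g$ is $1$. At $\p\mid p$, the Euler--Poincar\'e measure is $\prod_n(1-\Nm\p^{n-1})$ times the measure giving $\Sp_{2g}(\OO_\p)$ volume $1$. If $B$ ramifies at $\p$, the same holds for the transferred measure, with the additional sign $(-1)^{g(g+1)/2}=\prod_n(-1)^{n/2}$. For these facts see \cite{Se2,Ko}. Since $\dim G_g=\sum_n(2n-1)$, we find
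$$\int\prod_j\prod_nb_{n,j}=\prod_n\bigg(\pm(-1)^{r_1n/2}(2\pi)^r|d_F|^{n-\frac12}\Big(\frac{(n-1)!}{(2\pi)^n}\Big)^{[F:\Q]}\zeta_F(n)\prod_{\p\mid p}(1-\Nm\p^{n-1})\bigg).$$
By the functional equation, the $n$-th factor is $\pm2^{-r_1}\zeta_F^*(1-n)\prod_{\p\mid p}(1-\Nm\p^{n-1})$.
\end{proof}

Define $\X_\n$ like $\X$, but allowing ramification at $p\n$. Put
$$\Lambda_m:=(\Z/p^m)[\Gal(F(\mu_{p^m})/F)]^+.$$
Let $A_\n$ be the plus part of the Galois group of the maximal abelian extension of $F(\mu_{p^m})$ of exponent $p^m$ unramified outside $p\n$. Then $\X_\n\otimes_\Lambda\Lambda_m$ is the kernel of $A_\n\to\Gal(F(\mu_{p^{2m}})/F(\mu_{p^m}))$. So it contains the image of every $\phi_\q$. We put
$$N_\n:=(\X_\n\otimes_\Lambda\Lambda_m)/\langle\phi_\q\ ;\ \q\mid\n\rangle.$$

\begin{proposition}\label{relations}
The mass $Z_g(\n,\sigma)$ depends only on the image of $\sigma$ in $N_\n^r$. Moreover, the following hold.
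\begin{enumerate}
\item For any presentation of $N_\n$ of deficiency $r$ over $\Lambda_m$,
$$Z_g(\n,\sigma)\prod_{i=1}^g\det\nolimits_{N_\n}(\sigma')[i]\approx Z_g(\n,\sigma')\prod_{i=1}^g\det\nolimits_{N_\n}(\sigma)[i].$$
\item For an auxiliary prime $\q\nmid\n$, and with a sign independent of $g$,
$$Z_g(\n\q,(\tau_\q,\sigma_2,\dots,\sigma_r))\approx(\pm2)^g\,Z_g(\n,(\phi_\q,\sigma_2,\dots,\sigma_r)).$$
\end{enumerate}
\end{proposition}

\begin{proof}
We work modulo $p^m$ on the covering $M(\n)$ of $M_g$ where the lines are ordered. It carries a local system of projective $\OO_F[1/p\n]$-modules. So $c_n(\rho)$ is defined for every $\rho$ fixing $\mu_{p^m}$, and it is a linear function of the image of $\rho$ in $A_\n\otimes_{\Lambda,\kappa^n}\Z/p^m$.

Let $\q\mid\n$ and let $\rho$ lie in the chosen decomposition group. Let $\mathcal R$ be the sheaf of continuous functions on $M(\n)$ which locally take values in finite extensions of $F_\q$. It is a sheaf of local rings with an action of $\rho$, and its Kummer sequence is exact. The Chern classes of \cite{Gr} are functorial for locally ringed topoi, so we may compute $c_n(\rho)$ after extending scalars to $\mathcal R$. There the bundle $E_\q$ splits as $\bigoplus_i(L_i\oplus L_i^{-1})$.

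Write $c_1(L_i)=t_i+\ell_i(\rho)\times[S^1]$. Up to a universal sign, $\ell_i(\rho)$ is the class of the pushout of $L_i\setminus0$ along the Kummer character of $\rho$. Thus $\ell_i(\phi_\q)=\pm a_{\q,i}$ and $\ell_i(\tau_\q)=\pm v_{\q,i}$, where $v_{\q,i}$ is the class of the $i$-th coordinate $M(\n)\to\R/\Z$ of the apartment. The Whitney formula gives
\begin{equation}\label{local}
c_n(\rho)=\sum_i\frac{\partial c_n}{\partial t_i}\,\ell_i(\rho),\qquad\omega_{G_g}(\rho)=\det\Big(\frac{\partial c_n}{\partial t_i}\Big)\prod_i\ell_i(\rho).
\end{equation}

As $p$ is odd, $a_{\q,i}^2=0$. So the product of $c_n(\phi_\q)$ with $a_\q=\prod_ia_{\q,i}$ vanishes. Therefore the integrand is a multilinear function of the elements
$$\sigma_1\wedge\dots\wedge\sigma_r\in\textstyle\bigwedge^r(N_\n\otimes_{\Lambda,\kappa^n}\Z/p^m),\qquad n=2,4,\dots,2g.$$
This proves the first assertion, and (1) follows from Lemma \ref{cramer}.

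For (2), work on $M(\n\q)$ and put $v_\q=\prod_iv_{\q,i}$. By \eqref{local}, for any class $y$,
$$\omega_{G_g}(\tau_\q)\,y\,a_\q=(\pm1)^g\,\omega_{G_g}(\phi_\q)\,y\,v_\q.$$
Integrating against $v_\q$ amounts to integrating over the fibre of $M(\n\q)\to\R^g/\Z^g$ at $0$. This fibre is a bundle over $M(\n)$ with fibre $\Sp_{2g}(\OO_\q)/(\OO_\q^\times)^g$, and the remaining classes are pulled back from $M(\n)$. With $q=\Nm\q$, the last space has measure
$$q^{g^2}\prod_{i=1}^g\frac{q^{2i}-1}{q-1}\equiv2^gg!\pmod{p^m}.$$
The factor $g!$ cancels against the degree of the ordering at $\q$.
\end{proof}

\section{On the integrality of the masses}

In this section $\n\ne1$ and $\sigma$ are fixed, and $Z_g=Z_g(\n,\sigma)$. Sums over $\delta$ run over the conjugacy classes of elements of $p$-power order in $G_g(F)$. Only finitely many of these have fixed points on $\Y_g$. Let $\operatorname{rk}\delta$ be the $B$-rank of $V_g^\delta$.

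\begin{proposition}\label{integral}
The sums $\sum_\delta I(\delta)$ and $\sum_\delta Q^{\operatorname{rk}\delta}I(\delta)$ lie in $\Z_p$.
\end{proposition}

\begin{proof}
Let $P$ be a $p$-subgroup of $\overline G_g$. We construct a section on $M_g$ to which Proposition \ref{degree} applies, and whose classes on the fixed loci are the integrands of the masses.

\emph{Step 1: the complex places.} Fix $j$, and let $U=\Sp(g)$, with Lie algebra $\mathfrak u$. The $p$-completed \'etale homotopy type of $BG_{g,\overline F}$ is a model of $\widehat{BU}$ on which $\sigma_j$ acts \cite{Su,Fr}. The map $BG_g(F)\to\widehat{BU}$ induced by $\iota_j$ is invariant, since it comes from a morphism defined over $F$. This construction is functorial in the $F$-group.

By (T3), $\sigma_j$ is homotopic to the identity. A choice of homotopy gives a map $BG_g(F)\times S^1\to\widehat{BU}$, that is, a lift to the free loop space. The free loop space of $BU$ is $EU\times_UU$, for the conjugation action. So the lift is a section of a bundle with fibre $\widehat U$. Compose it with the equivariant map $U\to S^{\mathfrak u}$ that collapses the complement of a small ball around $1$. We get a section of a bundle over $BG_g(F)$ with fibre $\widehat{S^{\mathfrak u}}$.

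Pull this section back to the Borel construction of the $P$-space $\overline M_g$. Let $\mathbf S\supseteq S^{\mathfrak u}$ be a $U$-CW approximation of $\Map(EU,\widehat{S^{\mathfrak u}})$. By adjunction we obtain a $P$-equivariant section $s_j$ of the associated bundle $\mathcal F_j$ with fibre $\mathbf S$, first on $\overline M_g$ and then on $M_g$. Multiplication by $i$ identifies the bundle with fibre $\mathfrak u$ with the tangent bundle $T_j$ of the $j$-th factor of $D_g$. By (T1), the $P'$-fixed points of a fibre of $\mathcal F_j$ form the $p$-completion of $S^{T_j^{P'}}$. We have $T_j^{P'}\ne0$, because a subgroup of odd order of $U$ centralizes a circle.

\emph{Step 2: the class of $s_j$ on the locus of $\delta$ is $\omega_J(\sigma_j)$.} The morphism $J\times\langle\delta\rangle\to G_g$ is defined over $F$. Hence the equivalence (T2) between $\widehat{BU_J}$ and a component of $\Map(B\langle\delta\rangle,\widehat{BU})$ commutes with $\sigma_j$. The homotopy chosen above thus induces a homotopy from $\sigma_j$ to the identity on $\widehat{BU_J}$. The collapse map of $U$ restricts to that of $U_J$. Therefore $s_j^\delta$ is obtained by applying the construction of Step 1 to $J$.

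Let $dy$ be the slant product with $[S^1]$ of the pullback of $y$ by the evaluation map. By Leray--Hirsch, the cohomology of $EU_J\times_{U_J}U_J$ is the exterior algebra over $H^*(BU_J)$ on the $dy$, and $dy$ restricts on a fibre to the suspension of $y$. The pullback of the Thom class by the collapse map is the class of the unit section. It is killed by every $dy$, because $dy$ restricts to zero on that section. So it is a multiple of $\prod dy$, and restriction to a fibre shows that it equals $\prod dy$. Finally, $dy$ pulls back to $y(\sigma_j)$, by the uniqueness of the equivariant lift of $y$.

\emph{Step 3: the auxiliary primes.} Fix $\q\mid\n$, and let $M'\to M_g$ be the covering of degree $g$ given by the choice of a line $L_i$. On $M'$ we have the $\Z/p^m$-torsor defined by this line and $\chi_\q$. A stabilizer in $P$ acts on the line by roots of unity of order at most $|P|\le p^m$, hence trivially on the torsor. So the torsor is classified by a $P$-invariant map $M'\to B(\Z/p^m)$.

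Taking the smash product over the $g$ sheets gives an equivariant section $s_\q$ of a bundle $\mathcal F_\q$ with fibre $B(\Z/p^m)^{\wedge g}$. This fibre contains $(S^1)^{\wedge g}$, the compactified tangent space of the apartment. Its $P'$-fixed points are the smash power indexed by the $P'$-orbits of lines. The class of $s_\q^\delta$ is therefore $a_\q^\delta$.

\emph{Step 4.} Let $\mathcal F$ and $s$ be the fibrewise smash products of all these bundles and sections. Since $r\ge1$ and $\n\ne1$, the theorems of K\"unneth and Hurewicz give the hypotheses of Proposition \ref{degree}. We apply it separately to the components of each sign.

Define a class function $d$ on $\overline G_g$ as follows. On an element $\bar\delta$ of $p$-power order, $d(\bar\delta)$ is a representative of the signed integral over $M_g^{\bar\delta}$ of the integrand of the masses. On other elements $d=0$. We have shown that $d|_P$ differs from a virtual character by a class function with values in $p^{m-C}\Z_p\subseteq|P|\Z_p$. So $d|_P$ is a $\overline\Z_p$-combination of characters. The same then holds on every subgroup $P\times P_1$ with $|P_1|$ prime to $p$. By Brauer's induction theorem it holds on $\overline G_g$.

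Consequently $|\overline G_g|^{-1}\sum d(\bar\delta)\chi(\bar\delta)$ is integral for every character $\chi$. The union of the $M_g^{\bar\delta}$ is the union of the quotients $J(F)\backslash\Y_g^\delta$, with bases modulo $\el$ added. So the trivial character gives the first sum. The permutation character of $(\OO_F/\el)^{2g}$ gives the second.
\end{proof}

Put $Z_g':=\sum_{\operatorname{rk}\delta=0}I(\delta)$ and $Z_0':=1$.

\begin{proposition}\label{product}
If $a+b=g$, then $\sum_{\operatorname{rk}\delta=a}I(\delta)\approx Z_aZ_b'$.
\end{proposition}

\begin{proof}
The classes with $\operatorname{rk}\delta=a$ are those of the elements $1\oplus\delta'$ on $V_a\oplus V_b$, where $\delta'$ runs over the classes in $G_b(F)$ without nonzero fixed vectors. The centralizer is $J=G_a\times J'$. We have $D_g^\delta=D_a\times D_b^{\delta'}$. Since $p$ is inverted, we also have $\mathcal L_g^\delta=\mathcal L_a\times\mathcal L_b^{\delta'}$. By Remark \ref{EP} we may replace $\Sigma_g^\delta$ by $\Sigma_a\times\Sigma_b^{\delta'}$. Each $\Omega_{g,\q}^\delta$ contains $\Omega_{a,\q}\times\Omega_{b,\q}^{\delta'}$ as a clopen subset. The integrand, the orientation and the measure are multiplicative, so these subsets contribute $Z_aI(\delta')$.

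It remains to show that the rest contributes zero. Partition it according to the first $\q$ at which the frame is not compatible with $V_a\oplus V_b$. At this prime there are $\delta$-orbits of lines $L_i$ of length greater than $1$ whose span contains a nonzero fixed vector. Let $W$ be the sum of the fixed lines in the spans of these orbits. Define $W'$ in the same way from the $L_i'$. For $\varepsilon\in\mu_{p^m}(F_\q)$, let $t_\varepsilon\in J(F_\q)$ act by $\varepsilon$ on $W$, by $\varepsilon^{-1}$ on $W'$, and trivially on $(W\oplus W')^\perp$.

Moving the point of $\Omega_{g,\q}^\delta$ by $t_\varepsilon$ does not change $W$ or $W'$. So we get an action of $\mu_{p^m}$ that commutes with $J(F)$ and preserves orientations. We claim that it is free on the covering of $J(F)\backslash\Y_g^\delta$ used to define the mass. Suppose that $t_\varepsilon x=hx$ with $h\in J(F)$. Then $h$ has finite order and fixes a basis modulo $\el$, so $h=1$. A line in one of the above orbits is not an eigenline of $t_\varepsilon$ unless $\varepsilon=1$. This proves the claim.

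The classes $\omega_J(\sigma_j)$ descend to the quotient by $\mu_{p^m}$, because they come from $BJ(F)$. The torsors descend too, because the action lifts to the lines. The integral is therefore a multiple of $p^m$.
\end{proof}

Let $w$ be the number of $p$-power roots of unity in $H$. It has the same valuation as $Q^e-1$.

\begin{proposition}\label{torus}
We have $Z_g'=0$ for $0<g<e$. If $\sigma_1,\dots,\sigma_r$ generate $N_\n$, then $wZ_e'\in\Z_p^\times$.
\end{proposition}

\begin{proof}
A nontrivial $p$-power root of unity has degree at least $2e$ over $F$, with equality only if it lies in $H$. This proves the first claim. For $g=e$ it shows that $F[\delta]\cong H$, so $J$ is the norm one torus of $H/H^+$. The eigenvalues of $\delta$ form one of the $(w-1)/2e$ Galois orbits in $\mu_w\setminus1$. Fix such an orbit.

We first count the classes $\delta$ that have fixed points. Since $H$ splits $B$, there is a unique $H\otimes_FB$-module of $B$-rank $e$. The hermitian forms on it for which $\delta$ is unitary form a line over $H^+$. Their isometry classes are thus a torsor under $(H^+)^\times/\Nm_{H/H^+}H^\times$. Positivity singles out one local class at each real place of $H^+$. At a prime not above $p$ the extension $H/H^+$ is unramified, and the existence of a $\delta$-stable self-dual lattice again singles out one local class. There is no condition at the $s\ge1$ primes above $p$, and none of them splits. By class field theory there are $2^{s-1}$ classes.

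Let $l$ be the number of primes dividing $\n$. For each of these classes the fixed locus is described as follows.
\begin{itemize}
\item $D_e^\delta=\R^{er}$.
\item $J(F\otimes\Q_p)$ is compact, so $\Sigma_e^\delta$ may be replaced by a point.
\item $\mathcal L_e^\delta$ is a torsor under the group of fractional ideals $\mathfrak a$ of $\OO_H[1/p\n]$ with $\mathfrak a^{1+c}=1$. The number $h$ of $J(F)$-orbits has the same $p$-part as $|Cl(\OO_H[1/p\n])_p^-|$. Each stabilizer is the group $\mathcal E$ of $p\n$-units of norm one.
\item As $e<p$, a fixed frame consists of eigenlines. So $\Omega_{e,\q}^\delta$ consists of $2^e$ copies of $\R^e$. Exchanging $L_i$ and $L_i'$ reverses both $a_{\q,i}$ and the orientation, so the copies contribute equally.
\end{itemize}
By Dirichlet's theorem, $\mathcal E/\mathcal E_{\rm tors}$ is a lattice in $\R^{e(r+l)}$. On the quotient torus, the integrand is the product of the Kummer characters of the conjugates of the $\sigma_j$ and $\phi_\q$ under representatives of $\Gal(H^+/F)$. Let $\Delta$ be the determinant of these $e(r+l)$ characters on $\mathcal E/\mathcal E_{\rm tors}$. These data depend only on the torus $J$, so
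$$Z_e'\approx\frac{w-1}{2e}\cdot2^{s-1}\cdot2^{el}\cdot\frac{h\,\Delta}{|\mathcal E_{\rm tors}|}.$$

The $p$-part of $|\mathcal E_{\rm tors}|$ is $w$. Let $\overline\X_\n$ be the quotient of $\X_\n$ by the radical of $\Lambda$. By Kummer theory, $\Hom(\overline\X_\n,\mu_p)$ is $H^1(\OO_H[1/p\n],\mu_p)^-$ modulo the image of $\mu_w$. Hence there is an exact sequence
$$0\to(\mathcal E/\mathcal E_{\rm tors})/p\to\Hom(\overline\X_\n,\mu_p)\to Cl(\OO_H[1/p\n])[p]^-\to0.$$
The first term has dimension $e(r+l)$. By hypothesis, the $e(r+l)$ conjugates above span $\overline\X_\n$. So the last term vanishes and the conjugates form a basis. Thus $h$ and $\Delta$ are units.
\end{proof}

\begin{theorem}\label{congruence}
Suppose that $\n\ne1$ and that $\sigma_1,\dots,\sigma_r$ generate $N_\n$. Then $Z(t)=\sum_{g\le g_0}Z_gt^g$ satisfies
$$Z(Qt)/Z(t)\in\Z_p[t]\pmod{t^{g_0+1}},\qquad(Q^e-1)Z_e\in\Z_p^\times.$$
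\end{theorem}

\begin{proof}
Put $Z'(t)=\sum Z_g'\,t^g$. By Propositions \ref{integral} and \ref{product}, both $Z(t)Z'(t)$ and $Z(Qt)Z'(t)$ are integral modulo $t^{g_0+1}$, with constant term $1$. Dividing gives the first claim. The coefficient of $t^e$ in $Z(t)Z'(t)$ is $Z_e+Z_e'$, so the second claim follows from Proposition \ref{torus}.
\end{proof}

\section{Iwasawa theoretic considerations}

We use two standard consequences of the weak Leopoldt conjecture, which is a theorem for $H_\infty$; see \cite[(11.3.2), (11.3.5)]{NSW}. There are exact sequences
\begin{gather}
0\to\Lambda^k\to\Lambda^{k+r}\to\X\to0,\label{resolution}\\
0\to\bigoplus_{\q\mid\n}\Lambda/({\rm Frob}_\q-\Nm\q)\to\X_\n\to\X\to0,\label{inertia}
\end{gather}
where the summand at $\q$ is generated by $\tau_\q$. Fix the presentation \eqref{resolution}, and take $\nu=\max(k,1)$.

By \eqref{soule}, $\X\otimes_{\Lambda,\kappa^{2i}}\Q_p$ has dimension $r$ for every $i\ge1$. Both $z_{2i}$ and $\det_\X(\cdot)[i]$ are nonzero alternating $r$-forms on this space. So there are $u_i\in\Q_p^\times$ with
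\begin{equation}\label{defu}
z_{2i}(\sigma)=u_i\,\frac{\det_\X(\sigma)[i]}{Q^i-1}\qquad\text{for all }\sigma\in\X^r.
\end{equation}
Our task is to interpolate the $u_i$.

\begin{proposition}\label{primes}
For $m$ large there are a product $\n$ of $\nu$ auxiliary primes, generators $\sigma_1,\dots,\sigma_r$ of $N_\n$, and $\beta\in\Lambda^\times$ such that
$$Z_g(\n,\sigma)\approx\prod_{i=1}^g\frac{u_i\,\beta[i]}{Q^i-1}\qquad(g\le g_0).$$
\end{proposition}

\begin{proof}
We first describe the presentations that we use. The elements ${\rm Frob}_\q-\Nm\q$ vanish in $\Lambda_m$. So by \eqref{inertia}, $\X_\n\otimes\Lambda_m$ is generated by lifts of the $k+r$ generators of $\X$ and by the $\tau_\q$, subject only to lifts of the $k$ relations. Adding the relations $\phi_\q$ gives a presentation of $N_\n$ of deficiency $r$.

For a new prime $\q$ put
$$N':=(\X_{\n\q}\otimes\Lambda_m)/\langle\phi_{\q'}\ ;\ \q'\mid\n\rangle.$$
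The presentation of $N_\n=N'/\langle\tau_\q\rangle$ lifts to one of $N'$ with the extra generator $\tau_\q$. This in turn gives a presentation of $N_{\n\q}=N'/\langle\phi_\q\rangle$, for which
\begin{equation}\label{swap}
\det\nolimits_{N_{\n\q}}(\tau_\q,\sigma_2,\dots,\sigma_r)=\pm\det\nolimits_{N_\n}(\phi_\q,\sigma_2,\dots,\sigma_r).
\end{equation}

By induction on $l\le\nu$, we construct a product $\n$ of $l$ primes with the following properties.
\begin{enumerate}
\item[(a)] There is $\eta\in\Z_p^\times$ such that, for all $\sigma$ and all $g\le g_0$,
$$Z_g(\n,\sigma)\approx\prod_{i=1}^g\frac{\eta\,u_i\det_{N_\n}(\sigma)[i]}{Q^i-1}.$$
\item[(b)] For some $\sigma$, the valuations of $\det_{N_\n}(\sigma)[i]$, $1\le i\le g_0$, are bounded.
\item[(c)] $N_\n$ is generated by $\max(r,r+k-l)$ elements.
\end{enumerate}
For $l=0$, (a) is Proposition \ref{mass}, (b) holds for a generic $\sigma\in\X^r$ chosen independently of $m$, and (c) is clear.

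Suppose that $\n$ has been constructed. For $j\in\Z/e$, let $d_j(N)$ be the minimal number of generators of the $\Lambda^{(j)}$-component of a module $N$. Consider the Selmer group of classes in $H^1(F,\Fp(2j))$ that are unramified outside $p\n$ and vanish at $\phi_{\q'}$ for all $\q'\mid\n$. By inflation--restriction its dimension is $d_j(N_\n)+\dim H^0(F,\Fp(2j))$. Let $S_j\subseteq H^1(F,\Fp(1-2j))$ be the dual Selmer group.

By Assumption \ref{assumption}, $H^0(F_\p,\Fp(1-2j))=0$ for $\p\mid p$. So in the Greenberg--Wiles formula \cite[(8.7.9)]{NSW}, the primes above $p$ contribute $[F:\Q]$, the infinite places contribute $-r_1-r$, and all other primes contribute $0$. Relaxing the condition at a new auxiliary prime $\q$ contributes $1$. Hence
\begin{equation}\label{count}
d_j(N_\n)=r+\dim S_j,\qquad d_j(N')=r+1+\dim\{\psi\in S_j\ ;\ \psi(\phi_\q)=0\}.
\end{equation}

Since $r\ge1$, there is $\varphi_0\in N_\n$ that is nonzero modulo each maximal ideal of $\Lambda$. Take $\sigma$ as in (b), and put $\varphi=\varphi_0+p^a\sigma_1$ with $1\le a\le g_0+1$. For each $i\le g_0$, the valuation of $\det_{N_\n}(\varphi,\sigma_2,\dots,\sigma_r)[i]$ is at most that of $p^a\det_{N_\n}(\sigma)[i]$, except for at most one value of $a$. Choose $a$ that is not exceptional for any $i$.

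For each $j$ with $S_j\ne0$, pick a nonzero $\psi_j\in S_j$. The restrictions of the $\psi_j$ to $H_\infty$ are nonzero homomorphisms. They belong to distinct odd eigenspaces for the torsion subgroup of $\G$, whereas $N_\n$ is even. So $\varphi$ has a lift in $\Gal(\overline F/H_\infty)$ at which no $\psi_j$ vanishes. By Chebotarev's theorem there is an auxiliary prime $\q\nmid\n$ such that $\phi_\q$ maps to $\varphi$ in $N_\n$ and all $\psi_j(\phi_\q)$ are nonzero.

Now $\phi_\q$ is nonzero in $N'$ modulo each maximal ideal. By \eqref{count},
$$d_j(N_{\n\q})=d_j(N')-1=\max(r,d_j(N_\n)-1).$$
This gives (c) for $\n\q$. By \eqref{swap}, (b) holds for the tuple $\sigma'=(\tau_\q,\sigma_2,\dots,\sigma_r)$. By \eqref{swap} and Proposition \ref{relations}(2), (a) holds for $\sigma'$, with $\pm2\eta$ in place of $\eta$. Proposition \ref{relations}(1) extends (a) to all tuples, since by (b) we only divide by a number of bounded valuation. The induction is complete.

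For $l=\nu$, choose $r$ generators $\sigma$ of $N_\n$. Then $\det_{N_\n}(\sigma)$ is a unit of $\Lambda_m$. Take for $\beta$ any lift of $\eta\det_{N_\n}(\sigma)$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{general}]
For $\beta\in\Lambda^\times$ put
$$Z^\beta(t):=\sum_{g\ge0}\ \prod_{i=1}^g\frac{u_i\,\beta[i]}{Q^i-1}\ t^g.$$
Fix $g_0\ge e$. The coefficients of $Z(Qt)/Z(t)$ up to degree $g_0$ are fixed polynomials in $Z_1,\dots,Z_{g_0}$, and the masses have bounded denominators. So Proposition \ref{primes} and Theorem \ref{congruence}, with $m$ large, give a $\beta$ such that $Z^\beta$ satisfies the hypotheses of Lemma \ref{series} modulo $t^{g_0+1}$.

The set of such $\beta$ is closed in the compact group $\Lambda^\times$, and it shrinks as $g_0$ grows. Hence one $\beta$ works for all $g_0$. Lemma \ref{series} now provides $f\in\Lambda^\times$ and $\xi\in\Lambda$. No coefficient of $Z^\beta$ vanishes, so $\xi[i]\ne0$ for all $i\ge0$. Dividing consecutive coefficients gives
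\begin{equation}\label{final}
u_i=\frac{f[i]}{\beta[i]}\cdot\frac{\xi[i]}{\xi[i-1]}\qquad(i\ge1).
\end{equation}
Since $\xi'[i]=\xi[i-1]$, equation \eqref{defu} shows that
$$\zeta_\sigma:=\frac f\beta\cdot\frac\xi{\xi'}\cdot\frac{\det_\X(\sigma)}{\gamma-1}$$
has the required values. It is unique because a nonzero element of $\Lambda^{(j)}$ has finitely many zeros. As $\det_\X(\sigma)$ generates the Fitting ideal of $\X/\langle\sigma_1,\dots,\sigma_r\rangle$, this proves Theorem \ref{general}.

If $F=H^+$, then $\Lambda=\Lambda^{(0)}$ and $\xi=1$. This proves Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minus}]
The plus part of the complex computing the $\Z_p$-homology of $\OO_{H_\infty}[1/p]$ has homology $\Z_p$ in degree $0$, $\X$ in degree $1$, and none elsewhere. Its $\Lambda$-dual computes Iwasawa cohomology, with the action of $\G$ inverted. Since $\Z_p$ has projective dimension $1$ over $\Lambda$, we get
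$$\Ext_\Lambda^1(\X,\Lambda)\cong\varprojlim_{H'}H^2(\OO_{H'}[1/p],\Z_p(1))^-,$$
where $H'$ runs over the layers of $H_\infty/H$ and $\gamma$ acts on the right as $\kappa(\gamma)\gamma^{-1}$.

By Assumption \ref{assumption}, $c$ fixes every prime of $H'$ above $p$. So neither the classes of these primes nor their Brauer groups contribute to the minus part, and the Kummer sequence identifies the right side with $X^-$.

The left side is presented by the transpose of the matrix in \eqref{resolution}. Its Fitting ideal is generated by the $k\times k$ minors, hence by the elements $\det_\X(\sigma)$. These agree with the $(\gamma-1)\zeta_\sigma$ up to a unit.
\end{proof}

\begin{remark}\label{last}
By \eqref{final}, the element $\xi$ constructed above is a unit if and only if $u_1,\dots,u_{e-1}$ are $p$-adic units. In that case Theorem \ref{main} and Corollary \ref{minus} hold over $F$ itself, with the same proofs. The statement $u_i\in\Z_p^\times$ is the $p$-part of the cohomological Lichtenbaum conjecture for $\zeta_F^*(1-2i)$. Our method shows that the products $u_1\cdots u_g$ are always integral, and that they are units when $e$ divides $g$. It gives no unit statement for $0<g<e$, because $G_g(F)$ then has no elements of order $p$.
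\end{remark}

\end{document}
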